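\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}

\title{Optimal Rates in the Almost Sure Invariance Principle\\ for Random Distance Expanding Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain the Koml\'os--Major--Tusn\'ady rates $o(n^{1/p})$ and $O(\log n)$ in the quenched almost sure invariance principle for random distance expanding maps with a nonuniform decay of correlations, and we show that they are optimal. The method also gives the rate $O(\log n)$ for H\"older observables of deterministic nonuniformly expanding maps with exponential tails, as conjectured by Cuny, Dedecker, Korepanov and Merlev\`ede.
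\end{abstract}

\section{Introduction}

This paper determines the error term in the quenched almost sure invariance principle (ASIP) for the random distance expanding maps of \cite{MSU,DH}. The dynamics consists of compositions
\[
f_\om^n=f_{\sigma^{n-1}\om}\circ\dots\circ f_\om,\qquad \om\in\Om,
\]
driven by an invertible ergodic system $(\Om,\mathcal F,\bbP,\sigma)$ on which no mixing condition is imposed. For centered H\"older observables $\psi_\om$ and $\bbP$-a.e.\ $\om$, we couple the sums $S_n^\om\psi=\sum_{j<n}\psi_{\sigma^j\om}\circ f_\om^j$ with a Brownian motion evaluated at the variance of $S_n^\om\psi$. The error is governed by the size of the sums between consecutive visits to a set $E\subset\Om$ on which the dynamics has uniform estimates. If this size belongs to $L^p$ for some $p\ge2$, the error is $o(n^{1/p})$. If it is bounded, the error is $O(\log n)$.

Inducing on such a set goes back to Kifer \cite{Kifer}. Dragi\v cevi\'c and Hafouta \cite{DH} combined it with the spectral method of Gou\"ezel \cite{GO}. Under an $L^p$ condition with $p\ge6$, which implies ours, and assuming that the asymptotic variance is positive, they approximated $S_n^\om\psi$ by a sum of independent Gaussian variables with error
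\[
o(n^{a_p+\delta}),\qquad a_p=\frac p{4(p-1)}+\frac1p,
\]
and by a Brownian motion with error $o(n^{a_p/2+1/4+\delta})$. Other quenched or sequential versions of the ASIP appear in \cite{DFGTV,DH2,DHS,Haf,DoH}. They cover further classes of maps and observables, but their error exponents are not below $1/4$. To our knowledge no smaller exponent was available for random expanding maps over a general ergodic base, even with a uniform decay of correlations.

For independent identically distributed variables, the optimal errors are $o(n^{1/p})$ under a moment of order $p>2$ and $O(\log n)$ under an exponential moment. This is due to Koml\'os, Major and Tusn\'ady \cite{KMT} and Major \cite{Major}, and Sakhanenko \cite{Sak} treated different distributions. Berkes, Liu and Wu \cite{BLW} reached $o(n^{1/p})$ for functions of Bernoulli shifts; see \cite{KW} for a nonstationary version with uniform moment bounds. Their method was brought to deterministic dynamics in \cite{Kor,CDKM1,CDKM2}. The best rate that we know of for general H\"older observables, even of the doubling map, is $O(\log^2n)$, due to Cuny, Dedecker, Korepanov and Merlev\`ede \cite{CDKM2}. They conjectured $O(\log n)$ for the doubling map and for all nonuniformly expanding maps with exponential tails. That rate was known for bounded functionals of geometrically ergodic Markov chains \cite{MR}. We prove the conjecture in Section~\ref{sec:det}.

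Our main tool is an inequality for sequential systems (Theorem~\ref{thm:seq}) which requires neither uniformly bounded observables nor growth of the variance. Like Gou\"ezel, we add noise so that only small frequencies matter. The new point is that the noise is added only once. We show that a smoothed remainder plus the next block sum splits, up to a very small total variation error, into an independent summand and a new smoothed remainder. The remainder is carried from block to block, so that the errors do not accumulate. The independent summands have smooth, almost Gaussian densities, and we apply to them the dyadic construction of \cite{KMT}. Such distributions were considered by G\"otze and Zaitsev \cite{GZ}; we prove the version that we need. We also use the sequential martingale decomposition of \cite{CR}, a complex perturbation argument in the spirit of \cite{HK,DoH}, and, as in \cite{DoH}, blocks defined in terms of the variance.

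We stress that none of the rates in our main result, Theorem~\ref{thm:main}, can be improved under its hypotheses (Proposition~\ref{prop:sharp}). All observables in this paper are real-valued; we do not treat the vector-valued case.

\section{Random distance expanding maps}\label{sec:maps}

We work in the setting of \cite[Section 2]{DH}. Let $\sigma$ be an invertible ergodic measure preserving transformation of a complete probability space $(\Om,\mathcal F,\bbP)$. Let $(\cX,\rho)$ be a compact metric space of diameter at most $1$, and let $\cE\subset\Om\times\cX$ be a measurable set with compact fibers $\cE_\om$. The maps $f_\om\colon\cE_\om\to\cE_{\sigma\om}$ are onto and jointly measurable in $(\om,x)$. We assume that there are $\xi>0$ and random variables $n_\om,D_\om\in\mathbb N$ and $\gamma_\om>1$ such that, for a.e.\ $\om$:
\begin{itemize}
\item (\emph{topological exactness}) $f_\om^{n_\om}$ maps every open ball of radius $\xi$ in $\cE_\om$ onto $\cE_{\sigma^{n_\om}\om}$;
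\item (\emph{pairing}) if $x,x'\in\cE_{\sigma\om}$ and $\rho(x,x')<\xi$, their preimages under $f_\om$ can be listed as $y_1,\dots,y_k$ and $y_1',\dots,y_k'$, with $k\le D_\om$ and $\rho(y_i,y_i')\le\gamma_\om^{-1}\rho(x,x')$.
\end{itemize}
Fix $\alpha\in(0,1]$. For $g\colon\cE_\om\to\mathbb C$ let $v(g)$ be the supremum of $|g(x)-g(x')|/\rho(x,x')^\alpha$ over $0<\rho(x,x')<\xi$. The norm $\|g\|_{\alpha,\xi}=\|g\|_\infty+v(g)$ defines a Banach algebra $\mathcal H_\om$.

We fix a random variable $H_\om\ge1$ with $\log H\in L^1(\bbP)$, and measurable functions $\phi,\psi\colon\cE\to\mathbb R$ with $v(\phi_\om),v(\psi_\om)\le H_\om$. Put
\[
\gamma_{\om,n}=\prod_{i<n}\gamma_{\sigma^i\om},\qquad
Q_\om=\sum_{j\ge1}H_{\sigma^{-j}\om}\,\gamma_{\sigma^{-j}\om,j}^{-\alpha}.
\]
Then $Q_\om<\infty$ a.s. Iterating the pairing property pairs the preimages $y,y'$ under $f_\om^n$ of points with $\rho(x,x')<\xi$ in such a way that
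\begin{equation}\label{eq:dist}
\rho(y,y')\le\gamma_{\om,n}^{-1}\rho(x,x'),\qquad
|S_n^\om\psi(y)-S_n^\om\psi(y')|\le Q_{\sigma^n\om}\,\rho(x,x')^\alpha,
\end{equation}
and the second bound holds for $\phi$ as well.

\subsection{Transfer operators}

Let $\cL_\om g(x)=\sum_{f_\om y=x}e^{\phi_\om(y)}g(y)$. By \cite[Theorem 3.1]{MSU} there are measurable families of numbers $\lambda_\om>0$, strictly positive functions $h_\om\in\mathcal H_\om$ and probability measures $\nu_\om$ with
\[
\cL_\om h_\om=\lambda_\om h_{\sigma\om},\qquad \cL_\om^*\nu_{\sigma\om}=\lambda_\om\nu_\om,\qquad\nu_\om(h_\om)=1.
\]
The measures $\mu_\om=h_\om\nu_\om$ satisfy $(f_\om)_*\mu_\om=\mu_{\sigma\om}$. We center the observable so that $\mu_\om(\psi_\om)=0$. Set $\hat\cL_\om g=\cL_\om(gh_\om)/(\lambda_\om h_{\sigma\om})$ and $\hat\cL_\om^n=\hat\cL_{\sigma^{n-1}\om}\cdots\hat\cL_\om$. By \cite[Lemma 3.18]{MSU} (see also \cite[Section 2.1]{DH}), there are $\lambda>0$ and finite random variables $K_1,K_2$ such that
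\begin{equation}\label{eq:MSU}
\|\hat\cL_\om^ng\|_\infty\le K_1(\om)K_2(\sigma^n\om)e^{-\lambda n}\|g\|_{\alpha,\xi}\qquad\text{if }\mu_\om(g)=0 .
\end{equation}
We collect the nonuniform quantities in the random variable
\[
\mathcal K(\om)=\max\{Q_\om,\ K_1(\om),\ K_2(\om),\ \|h_\om\|_\infty,\ \|1/h_\om\|_{\alpha,\xi}\}.
\]

\begin{lemma}\label{lem:induce}
Let $\om$ be typical, let $0=m_0<m_1<\cdots$, and suppose that $\mathcal K(\om_j)\le C_*$ for all $j$, where $\om_j=\sigma^{m_j}\om$. Put
\[
L_j=\hat\cL_{\om_j}^{m_{j+1}-m_j},\qquad L_j^n=L_{j+n-1}\cdots L_j,\qquad \Psi_j=S^{\om_j}_{m_{j+1}-m_j}\psi .
\]
There are $C_0$ and $\theta<1$, depending only on $C_*$ and $\lambda$, such that for all $j,n,r\ge0$ and $g\in\mathcal H_{\om_j}$,
\[
\|L_j^ng-\mu_{\om_j}(g)\|_{\alpha,\xi}\le C_0\theta^n\|g\|_{\alpha,\xi},\qquad
\|L_j(\Psi_j^rg)\|_{\alpha,\xi}\le C_0(1+\|\Psi_j\|_\infty)^r\|g\|_{\alpha,\xi}.
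\]
\end{lemma}

\begin{proof}
Let $\Gamma_j=\gamma_{\om_j,m_{j+1}-m_j}^{-\alpha}$. Since $H\ge1$, the definition of $Q$ gives $Q_{\om_{j+1}}\ge\Gamma_j(1+Q_{\om_j})$. Multiplying these inequalities, we get
\[
\Gamma_j\cdots\Gamma_{j+n-1}\le C_*\vartheta^{n-1},\qquad\vartheta=C_*/(1+C_*).
\]
Write $L_j^ng(x)=\sum_yJ(y)g(y)$, where $y$ runs over the preimages of $x$ and $\sum_yJ(y)=1$. By \eqref{eq:dist} and the bounds on $h$ at $\om_j$ and $\om_{j+n}$, paired preimages satisfy $|\log J(y)-\log J(y')|\le C\rho(x,x')^\alpha$. Thus $|J(y)-J(y')|\le CJ(y)\rho(x,x')^\alpha$, and
\[
\|L_j^ng\|_{\alpha,\xi}\le C\vartheta^nv(g)+C\|g\|_\infty .
\]
For centered $g$, apply this to the last $\lceil n/2\rceil$ operators, and apply both this and \eqref{eq:MSU} to the first $\lfloor n/2\rfloor$. The first assertion follows. For the second one, let $A=\|\Psi_j\|_\infty$. By \eqref{eq:dist}, $|\Psi_j^r(y)-\Psi_j^r(y')|\le C_*rA^{r-1}\rho(x,x')^\alpha$. Hence the norm in question is at most $C(A^r+rA^{r-1})\|g\|_{\alpha,\xi}\le C(1+A)^r\|g\|_{\alpha,\xi}$.
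\end{proof}

\section{A sequential version of the Koml\'os--Major--Tusn\'ady theorem}\label{sec:seq}

Let $(X_j,\mu_j)$, $j\ge0$, be standard Borel probability spaces, and let $T_j\colon X_j\to X_{j+1}$ be measure preserving. Let $x_0$ have law $\mu_0$ and put $x_{j+1}=T_jx_j$. We write $\bP$ and $\bE$ for probability and expectation on $(X_0,\mu_0)$ and on its extensions. The transfer operator $L_jg(x)=\bE[g(x_j)\mid x_{j+1}=x]$ is assumed to be given by a probability kernel concentrated on $T_j^{-1}\{x\}$, and $L_j^n=L_{j+n-1}\cdots L_j$. For real functions $\varphi_j$ with $\mu_j(\varphi_j)=0$ and an interval $I$ of integers, set
\[
S_I=\sum_{j\in I}\varphi_j(x_j),\qquad S_n=S_{[0,n)},\qquad\sigma_n^2=\bE S_n^2 .
\]
Let $(\cB_j,\|\cdot\|)$ be complex Banach spaces of integrable functions on $X_j$, with $\|\one\|=1$. We consider the following conditions, in which $C_0\ge1$, $\theta\in(0,1)$, $a_j>0$ and $g,g'\in\cB_j$ are arbitrary.
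\begin{itemize}
\item[(A1)] $\mu_j(|g|)\le C_0\|g\|$, and $\|L_j^ng-\mu_j(g)\|\le C_0\theta^n\|g\|$ for all $n\ge0$.
\item[(A2)] $|\varphi_j|\le a_j$, and $\|L_j(\varphi_j^rg)\|\le C_0a_j^r\|g\|$ for all integers $r\ge0$.
\item[(A3)] $\sup|g|\le\|g\|$ and $\|gg'\|\le\|g\|\,\|g'\|$.
\end{itemize}
Put $\|a\|_{q,n}=(\sum_{j<n}a_j^q)^{1/q}$. In this section $C$ and $c$ denote positive constants which depend only on $C_0$ and $\theta$.

\begin{theorem}\label{thm:seq}
Assume (A1)--(A3). For all $n\ge1$ and $q\ge2$ there is a coupling of $x_0$ with a standard Brownian motion $W$ such that
\[
\bP\Big(\max_{k\le n}|S_k-W(\sigma_k^2)|>Cq\,\|a\|_{q,n}\Big)\le e^{-q}.
\]
\end{theorem}

\begin{remark}
For fixed $q$ this is an analogue of Sakhanenko's inequality \cite{Sak}. For bounded $a_j$ and $q=\log n$ the error is $O(\log n)$. Thus the linear dependence on $q$, which is optimal by Proposition~\ref{prop:sharp}, is what yields the logarithmic rate.
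\end{remark}

We will use three standard facts. First, a joint law on standard Borel spaces can be realized by taking the second coordinate to be a function of the first and of a fresh uniform variable \cite[Theorem 6.10]{Kal}. New variables are always added in this way. Second, two laws can be coupled so that they differ with probability equal to their total variation distance. Third, if $\mu$ is a probability measure and $f,f'$ are probability densities with respect to $dy\otimes\mu$, then for every $R>0$,
\begin{equation}\label{eq:L1L2}
\|f-f'\|_1=2\int(f-f')_+\le2\sqrt{2R}\,\|f-f'\|_2+2R^{-2}\int y^2f .
\end{equation}

The proof of Theorem~\ref{thm:seq} is divided into six steps.

\medskip
\emph{First step: reduction to a reverse martingale.} Define $u_0=0$, $u_{j+1}=L_j(\varphi_j+u_j)$, and
\[
\tilde\varphi_j=\varphi_j+u_j-u_{j+1}\circ T_j,\qquad\tilde a_j=a_j+\|u_j\|+\|u_{j+1}\|.
\]
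By (A1) and (A2), $\|u_{j+1}\|\le C\sum_{i\le j}\theta^{j-i}a_i$, so that $\|\tilde a\|_{q,n}\le C\|a\|_{q,n}$. We have $L_j\tilde\varphi_j=0$. The multinomial theorem and (A3) show that $\tilde\varphi_j$ satisfies (A2) with $\tilde a_j$ in place of $a_j$. Put $M_k=\sum_{j<k}\tilde\varphi_j(x_j)$ and $t_k=\sum_{j<k}\mu_j(\tilde\varphi_j^2)$. Then
\begin{equation}\label{eq:mart}
S_k=M_k+u_k(x_k),\qquad\bE\big(M_k+\eta(x_k)\big)^2=t_k+\mu_k(\eta^2)
\end{equation}
for every bounded real function $\eta$ on $X_k$. Also, Markov's inequality for the $q$-th moment gives, for any numbers $c_k\ge0$ and any Brownian motion,
\begin{equation}\label{eq:osc}
\bP\Big(\max_k\sup_{0\le s\le c_k^2}|W(t_k+s)-W(t_k)|>Cq\Big(\sum_kc_k^q\Big)^{1/q}\Big)\le\tfrac12e^{-q}.
\end{equation}
Taking $c_k=\|u_k\|$, we see that it suffices to prove the following statement and apply it to $(\tilde\varphi_j)$.

\begin{proposition}\label{prop:mart}
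Assume (A1)--(A3) and $L_j\varphi_j=0$ for all $j$, so that $t_k=\sigma_k^2$. For $n\ge1$ and $q\ge2$ there is a Brownian motion $W$, independent of $x_n$, such that
\[
\bP\Big(\max_{k\le n}|S_k-W(t_k)|>Cq\,\|a\|_{q,n}\Big)\le\tfrac12e^{-q}.
\]
\end{proposition}

\emph{Second step: almost Gaussian densities.} We call a function $\Lambda$ \emph{admissible with variance $V>0$} if it is analytic near the closed unit disc, real on $[-1,1]$, and
\[
\Lambda(0)=\Lambda'(0)=0,\qquad\Lambda''(0)=V,\qquad|\Lambda'''(z)|\le V/10\quad\text{for }|z|\le1.
\]
Sums of admissible functions are admissible. We do not assume that $e^\Lambda$ is a Laplace transform. The next lemma shows that it is one up to an exponentially small error. We write $\hat p(t)=\int e^{ity}p(y)\,dy$.

\begin{lemma}\label{lem:dens}
There is an absolute constant $\nu_0\ge1$ with the following property. To each admissible $\Lambda$ with variance $V\ge\nu_0$ one can attach a positive probability density $p=p_\Lambda$, with $\log p$ locally Lipschitz, such that:
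\begin{itemize}
\item[(a)] $\|\hat p(t)-e^{\Lambda(it)}\one_{|t|\le1/2}\|_{L^2(dt)}\le Ce^{-cV}$;
\item[(b)] $-p'(y)/p(y)=y/V+e(y)$ a.e., where $|e(y)|\le C/V+\min\{y^2/V^2,\ |y|/(100V)\}$;
\item[(c)] $\int e^{y^2/(4V)}p(y)\,dy\le C$;
\item[(d)] $\|p_{\Lambda_1}*p_{\Lambda_2}-p_{\Lambda_1+\Lambda_2}\|_1\le Ce^{-cV_1}$ if the variances satisfy $V_1/V_2\in[1/20,20]$.
\end{itemize}
\end{lemma}

\begin{proof}
For real $|u|\le1/10$ and $|t|\le1/2$, Taylor's formula gives $|\Lambda''(u)-V|\le V/100$, $0\le\Lambda(u)\le0.51Vu^2$, and
\begin{equation}\label{eq:taylor}
\big|\Lambda(u+it)-\Lambda(u)-it\Lambda'(u)+\tfrac12\Lambda''(u)t^2\big|\le V|t|^3/60 .
\end{equation}
In particular $\operatorname{Re}\Lambda(u+it)\le0.51Vu^2-0.48Vt^2$. Consider the real function
\[
f(y)=\frac1{2\pi i}\int_{-i/2}^{i/2}e^{\Lambda(z)-zy}\,dz .
\]
Its Fourier transform is $e^{\Lambda(it)}\one_{|t|\le1/2}$, and $|f|\le1$. We will move the segment of integration to $\operatorname{Re}z=u$, where $|u|\le1/10$ and $uy\ge0$. The two horizontal segments then contribute at most $e^{-V/10}\min\{1,1/|y|\}$.

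For $|y|\ge V/20$, the choice $u=\sgn(y)/20$ gives
\begin{equation}\label{eq:outside}
|f(y)|\le e^{-|y|/50}+e^{-V/10}/|y| .
\end{equation}
For $|y|\le V/20$, let $u\in[-1/10,1/10]$ solve $\Lambda'(u)=y$. Since $|\Lambda'(u)-Vu|\le Vu^2/20$, this solution exists and satisfies $|u-y/V|\le y^2/(5V^2)$. We have $e^{\Lambda(u)-uy}\ge e^{-V/200}$, so the horizontal segments are exponentially smaller than this factor. By \eqref{eq:taylor}, the function $e^{\Lambda(u+it)-\Lambda(u)-ity}$ differs from the even function $e^{-\Lambda''(u)t^2/2}$ by at most $V|t|^3e^{-Vt^2/4}$. Integrating it against $1$ and against $-it$, we obtain
\[
f(y)=e^{\Lambda(u)-uy}\big((2\pi\Lambda''(u))^{-1/2}+O(V^{-1})\big),\qquad
f'(y)+uf(y)=e^{\Lambda(u)-uy}\,O(V^{-3/2}).
\]
Hence, if $\nu_0$ is large, on $|y|\le V/20$ we have $f>0$ and
\[
|f'/f+y/V|\le C/V+y^2/(5V^2).
\]

Let $\tilde p$ be the continuous function which equals $f$ on $|y|\le V/20$ and is a multiple of $e^{-y^2/(2V)}$ on each of the two remaining half-lines. By \eqref{eq:outside}, $\|\tilde p-f\|_2\le Ce^{-cV}$. Also $\int|y|\tilde p\le CV^2$. So on $[-1/2,1/2]$ the difference of the Fourier transforms of $\tilde p$ and $f$ is $CV^2$-Lipschitz and has $L^2$ norm at most $Ce^{-cV}$. Its value at $0$ is therefore exponentially small, that is, $\int\tilde p=1+O(e^{-cV})$. The density $p=\tilde p/\int\tilde p$ satisfies (a) and (b).

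Integrating (b) gives $|\log(p(y)/p(0))+y^2/(2V)|\le C|y|/V+y^2/(200V)$. It follows that $p(y)\le CV^{-1/2}e^{-y^2/(3V)}$, which proves (c). Finally, (a) and Plancherel's theorem give the bound in (d) for the $L^2$ norm. We pass to $L^1$ by \eqref{eq:L1L2}, with $R=e^{c'V_1}$ and $c'$ small.
\end{proof}

\emph{Third step: the dyadic construction.} Let $\Phi$ be the standard normal distribution function.

\begin{lemma}\label{lem:quant}
Let $g$ be a positive probability density with distribution function $F$, and with $\log g$ locally Lipschitz. Suppose that for some $\delta>0$ and $R\ge1$, almost everywhere,
\[
|g'(y)/g(y)+y|\le\delta(R^2+y^2),\qquad\text{and}\qquad\sgn(y)\,g'(y)/g(y)\le-1\ \text{ if }|y|\ge R.
\]
Then $|y-\Phi^{-1}(F(y))|\le C\delta(R^2+y^2)$ for all $y$.
\end{lemma}

\begin{proof}
Fix $y$. Put $B=R+|y|$ and $\Delta=C'\delta B^2$, where $C'$ will be a large absolute constant. Let $\gamma$ be the $N(\Delta,1)$ density, and set
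\[
\ell(u)=\log\frac{\gamma(y+u)/\gamma(y)}{g(y+u)/g(y)},\qquad k_+(u)=\frac{g(y+u)}{g(y)},\qquad k_-(u)=\frac{\gamma(y-u)}{\gamma(y)}.
\]
Then $\ell'(u)\ge\Delta-2\delta(B^2+u^2)$. So for $u\ge0$, both $\ell(u)$ and $-\ell(-u)$ are at least $(\Delta-2\delta B^2)u-\delta u^3$.

Each function $k=k_\pm$ satisfies $k'\le-k$ on $[B,\infty)$. Hence $\int_{2B}^\infty u^3k\le CB^3k(2B)\le CB\int_B^{2B}uk$, and therefore $\int_0^\infty u^3k\le CB^2\int_0^\infty uk$. Using $e^s\ge1+s$, we find for large $C'$ that
\[
\int_0^\infty e^{\ell(u)}k_+(u)\,du\ge\int_0^\infty k_+,\qquad\int_0^\infty e^{-\ell(-u)}k_-(u)\,du\ge\int_0^\infty k_- .
\]
These inequalities say that
\[
\frac{1-\Phi(y-\Delta)}{\gamma(y)}\ge\frac{1-F(y)}{g(y)},\qquad\frac{F(y)}{g(y)}\ge\frac{\Phi(y-\Delta)}{\gamma(y)}.
\]
Together they give $F(y)\ge\Phi(y-\Delta)$. By reflection, $F(y)\le\Phi(y+\Delta)$.
\end{proof}

\begin{lemma}\label{lem:KMT}
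Let $\Lambda_1,\dots,\Lambda_N$ be admissible, with variances $V_k\in[\nu,20\nu]$, where $\nu\ge\nu_0$. There is a coupling of independent variables $\zeta_k$ with densities $p_{\Lambda_k}$ and independent variables $Z_k\sim N(0,V_k)$ such that, for all $x\ge0$,
\[
\bP\Big(\max_{k\le N}\Big|\sum_{j\le k}(\zeta_j-Z_j)\Big|>C(\log2N+x)\Big)\le e^{-x}+CNe^{-c\nu}.
\]
\end{lemma}

\begin{proof}
After appending copies of $\nu z^2/2$ we may assume that $N=2^d$. For a dyadic interval $A$ of indices, let $\Lambda_A,V_A,Z_A$ be the sums over $A$, and let $p_A=p_{\Lambda_A}$. If $A$ has left half $A'$ and right half $A''$, put
\[
\lambda_A=V_{A'}/V_A,\qquad w_A^2=V_{A'}V_{A''}/V_A,\qquad\tilde Z_A=(Z_{A'}-\lambda_AZ_A)/w_A .
\]
The variables $\tilde Z_A$ are standard normal, independent of each other and of $Z_{[1,N]}$.

Let $\zeta_{[1,N]}$ be the quantile transform of $Z_{[1,N]}$ with density $p_{[1,N]}$. Given $\zeta_A=s$, let $y_A$ be the quantile transform of $\tilde Z_A$ with density
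\[
g(y)\propto p_{A'}(\lambda_As+w_Ay)\,p_{A''}((1-\lambda_A)s-w_Ay),
\]
and put $\zeta_{A'}=\lambda_As+w_Ay_A$ and $\zeta_{A''}=s-\zeta_{A'}$. This defines $\zeta_1,\dots,\zeta_N$, and $\zeta_A=\sum_{k\in A}\zeta_k$ for every $A$.

We first estimate the error. Since $V_{A'},V_{A''},w_A^2$ are comparable to $V_A$, Lemma~\ref{lem:dens}(b) gives
\[
|g'/g+y|\le\min\big\{CV_A^{-1/2}(1+s^2/V_A+y^2),\ \ |y|/100+|s|V_A^{-1/2}+C\big\}.
\]
Lemma~\ref{lem:quant} applies with $\delta=CV_A^{-1/2}$ and $R=C(1+|s|V_A^{-1/2})$. It yields
\[
w_A|y_A-\tilde Z_A|\le C\big(1+(\zeta_{A'}^2+\zeta_{A''}^2)/V_A\big).
\]
Similarly $|\zeta_A-Z_A|\le C(1+\zeta_A^2/V_A)$ for $A=[1,N]$.

Fix $k$ and let $\{k\}=A_0\subset\dots\subset A_d$ be the dyadic intervals containing $k$. Put $B_0=A_0$ and $B_i=A_i\setminus A_{i-1}$. Plot the partial sums of $\zeta_j-Z_j$ against those of $V_j$, and interpolate linearly between the dyadic points of a given generation. Subdividing $A$ adds a tent function of height $w_A(y_A-\tilde Z_A)$ supported on $A$. Therefore
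\begin{equation}\label{eq:chain}
\Big|\sum_{j\le k}(\zeta_j-Z_j)\Big|\le C\sum_{i=0}^d\Big(1+\frac{\zeta_{A_i}^2}{V_{A_i}}+\frac{\zeta_{B_i}^2}{V_{B_i}}\Big)\le C\sum_{i=0}^d\Big(1+\frac{\zeta_{B_i}^2}{V_{B_i}}\Big).
\end{equation}
The last bound is Young's convolution inequality, because $\zeta_{A_i}=\sum_{j\le i}\zeta_{B_j}$ and both $V_{A_i}$ and $V_{B_i}$ are comparable to $2^i\nu$.

We now identify the laws. Let $\pi_A$ be the law of $(\zeta_k)_{k\in A}$ when the procedure is started at $A$ with density $p_A$. Starting it with $p_{A'}*p_{A''}$ instead produces exactly $\pi_{A'}\otimes\pi_{A''}$. By Lemma~\ref{lem:dens}(d), these two laws are within $Ce^{-c|A|\nu}$ in total variation. Iterating along the chain $(A_i)$, the law of $(\zeta_{B_i})_i$ is within $Ce^{-c\nu}$ of $\bigotimes_ip_{B_i}$. By Lemma~\ref{lem:dens}(c),
\[
\bP\Big(\sum_i\zeta_{B_i}^2/V_{B_i}>y\Big)\le C^{d+1}e^{-y/4}+Ce^{-c\nu}.
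\]
Together with \eqref{eq:chain} and a union bound over $k$, this proves the required estimate. Iterating over the whole tree, the law of $(\zeta_k)_k$ is within $CNe^{-c\nu}$ of $\bigotimes_kp_{\Lambda_k}$. We obtain the exact law by changing $(\zeta_k)_k$ on an event of that probability.
\end{proof}

\emph{Fourth step: extracting independent summands.} In this step we use only (A1) and (A2).

\begin{lemma}\label{lem:pert}
There are $\ve>0$ and $\theta_1<1$, depending only on $C_0$ and $\theta$, such that the following holds when $a_j\le\beta$ on $I=[b,b')$ and $z\in\mathbb C$, $|z|\le\ve/\beta$. The function $\bE e^{zS_I}$ has an analytic logarithm $\Lambda_I(z)$, with $\Lambda_I(0)=0$ and $|\Lambda_I(z)|\le|I|$. Moreover, the functions
\[
h_I^z(x)=\bE[e^{zS_I}\mid x_{b'}=x]\big/\bE e^{zS_I}
\]
satisfy $\|h_I^z-h_J^z\|\le C\theta_1^{|J|}$ for every interval $J=[b'',b')\subset I$.
\end{lemma}

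\begin{proof}
On the centered functions in $\cB_j$, use the equivalent norm $|g|_j=\sup_{n\ge0}\theta^{-n}\|L_j^ng\|$. In these norms $L_j$ contracts by the factor $\theta$. Put $L_j^zg=L_j(e^{z\varphi_j}g)$. By (A2), $\|L_j^z-L_j\|\le C\ve$. So on the unit ball $|g|_j\le1$ we have $|\mu_{j+1}(L_j^z(1+g))-1|\le1/2$, and the map
\[
N_j(g)=\frac{L_j^z(1+g)}{\mu_{j+1}(L_j^z(1+g))}-1
\]
differs from $L_j$ by a map whose size and Lipschitz constant are at most $C\ve$. For small $\ve$, it sends the unit ball into the unit ball and contracts by the factor $\theta_1=(1+\theta)/2$.

Now $h_I^z=1+N_{b'-1}\circ\dots\circ N_b(0)$, and $\bE e^{zS_I}$ is the product of the $|I|$ denominators along this orbit. All the assertions follow.
\end{proof}

Let $I_k=[b_k,b_{k+1})$, $1\le k\le N$, be consecutive intervals with $b_1=0$, and let $B_k=S_{I_k}$. Let $G_k\sim N(0,g_k)$ be independent of $x_0$, and define
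\begin{equation}\label{eq:Lk}
\Lambda_k(z)=\Lambda_{I_{k-1}\cup I_k}(z)-\Lambda_{I_k}(z)+\tfrac12(g_{k-1}-g_k)z^2,\qquad2\le k\le N.
\end{equation}
The following lemma is the key to the proof.

\begin{lemma}\label{lem:carry}
Suppose that for each $2\le k\le N$ there are $\tau_k>0$ and $\nu_k\ge\nu_0$ such that:
\begin{itemize}
\item[(i)] $a_j\le\ve\tau_k$ on $I_{k-1}\cup I_k$, and $|I_k|\ge\nu_k$;
\item[(ii)] $\Lambda_k(\cdot/\tau_k)$ is admissible, with variance in $[\nu_k,20\nu_k]$;
\item[(iii)] $g_{k-1}\ge\tau_k^2\nu_k/3$ and $g_{k-1}+\Var(B_{k-1}+B_k)\le100\,\tau_k^2\nu_k$.
\end{itemize}
Then there are variables $\zeta_2,\dots,\zeta_N$ and $Y_1,\dots,Y_N$ with the following properties. The variables $\zeta_2,\dots,\zeta_N,x_{b_{N+1}}$ are independent, $\zeta_k/\tau_k$ has density $p_{\Lambda_k(\cdot/\tau_k)}$, and $Y_k$ has the law of $G_k+B_k$. Outside an event of probability at most $C\sum_ke^{-c\nu_k}$,
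\begin{equation}\label{eq:carry}
G_1+S_{b_{k+1}}=\zeta_2+\dots+\zeta_k+Y_k\qquad\text{for all }1\le k\le N.
\end{equation}
\end{lemma}

\begin{proof}
Fix $k\ge2$ and write $x=x_{b_{k+1}}$. Let $\zeta$ have the law prescribed for $\zeta_k$ and be independent of $(G_k,x_0)$. We claim that the laws of
\begin{equation}\label{eq:two}
(G_{k-1}+B_{k-1}+B_k,\ x)\qquad\text{and}\qquad(\zeta+G_k+B_k,\ x)
\end{equation}
are within $Ce^{-c\nu_k}$ in total variation.

By scaling we may take $\tau_k=1$. Given $x$, the characteristic functions of the first coordinates are
\[
e^{-g_{k-1}t^2/2}\,\bE[e^{it(B_{k-1}+B_k)}\mid x]\qquad\text{and}\qquad\hat p_{\Lambda_k}(t)\,e^{-g_kt^2/2}\,\bE[e^{itB_k}\mid x].
\]
Restrict the first one to $|t|\le1/2$, and in the second one replace $\hat p_{\Lambda_k}(t)$ by $e^{\Lambda_k(it)}\one_{|t|\le1/2}$. By (iii) and Lemma~\ref{lem:dens}(a), each change costs at most $Ce^{-c\nu_k}$ in $L^2(dt)$, uniformly in $x$. The resulting functions are bounded by $1$. By \eqref{eq:Lk}, their difference on $|t|\le1/2$ is
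\[
e^{-g_{k-1}t^2/2}\;\bE e^{it(B_{k-1}+B_k)}\;\big(h^{it}_{I_{k-1}\cup I_k}(x)-h^{it}_{I_k}(x)\big).
\]
By Lemma~\ref{lem:pert} and (i), this has norm at most $C\theta_1^{\nu_k}$ in $L^1(\mu_{b_{k+1}})$. Plancherel's theorem shows that the densities of the two pairs \eqref{eq:two} are within $Ce^{-c\nu_k}$ in $L^2(dy\otimes\mu_{b_{k+1}})$. The claim follows from \eqref{eq:L1L2} and (iii).

We construct the variables by induction, starting with $Y_1=G_1+B_1$. The induction hypothesis is that $(Y_{k-1},x_{b_k})$ has the law of $(G_{k-1}+B_{k-1},x_{b_k})$, and that this pair and $\zeta_2,\dots,\zeta_{k-1}$ are mutually independent.

Both $B_k$ and $x$ are functions of $x_{b_k}$. Hence $(Y_{k-1}+B_k,x)$ has the first law in \eqref{eq:two}. By maximal coupling conditionally on $x$, we find $Y'$ such that $(Y',x)$ has the second law and $\bP(Y'\ne Y_{k-1}+B_k)\le Ce^{-c\nu_k}$. Next, sample $(\zeta_k,Y_k)$ from the conditional law of $(\zeta,G_k+B_k)$ given that the second pair in \eqref{eq:two} equals $(Y',x)$. Then $\zeta_k+Y_k=Y'$, and $(\zeta_k,Y_k,x)$ has the law of $(\zeta,G_k+B_k,x)$. In particular $\zeta_k$ is independent of $(Y_k,x)$.

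The triple $(\zeta_k,Y_k,x)$ is a function of $(Y_{k-1},x_{b_k})$ and of fresh uniform variables, so it is independent of $(\zeta_2,\dots,\zeta_{k-1})$. This completes the induction. Summing the identities $Y_{k-1}+B_k=\zeta_k+Y_k$ gives \eqref{eq:carry}.
\end{proof}

\emph{Fifth step: bounds in terms of the variance.} From now on we are in the setting of Proposition~\ref{prop:mart}. Write $v_I=\bE S_I^2=\sum_{j\in I}\mu_j(\varphi_j^2)$.

\begin{lemma}\label{lem:bern}
After decreasing $\ve$, the following holds whenever $a_j\le\beta$ on $I$. For $|z|\le\ve/(2\beta)$ we have $|\Lambda_I'''(z)|\le C\beta(v_I+\beta^2)$. For $y>0$,
\[
\bP\Big(\max_{J\subset I}|S_J|>y\Big)\le C\exp\big(-c\min\{y^2/v_I,\ y/\beta\}\big),
\]
where $J$ runs over subintervals of $I$.
\end{lemma}

\begin{proof}
It suffices to prove that
\begin{equation}\label{eq:mgf}
\bE e^{zS_I}\le2e^{Cz^2v_I}\qquad\text{for real }z,\ |z|\le\ve/\beta .
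\end{equation}
Indeed, $\operatorname{Re}\Lambda_I(z)\le\log\bE e^{(\operatorname{Re}z)S_I}$, so the first assertion follows from the Borel--Carath\'eodory and Cauchy inequalities. The second follows from Doob's inequality for the reverse martingale.

Let $w_j=L_j(\varphi_j^2)\ge0$, $U_I=\sum_{j\in I}w_j(x_{j+1})$ and $s=4z^2$. Since $L_j\varphi_j=0$, we have $L_j(e^{2z\varphi_j})\le1+sw_j\le e^{sw_j}$. Integrating out the variables $x_j$ in increasing order gives $\bE e^{2zS_I-sU_I}\le1$. By the Cauchy--Schwarz inequality, $\bE e^{zS_I}\le(\bE e^{sU_I})^{1/2}$.

We bound the last expectation by Khasminskii's argument. We have $\|w_j\|\le C\beta^2$. So (A1) and (A3) give, for each interval $J=[b,b')\subset I$,
\[
\sup_x\bE[U_J\mid x_{b'}=x]\le v_J+C\beta^2 .
\]
Bound $U_J^r$ by $r!$ times the sum of the products over nondecreasing $r$-tuples of indices, and sum out the indices starting with the smallest. This gives $\bE[U_J^r\mid x_{b'}]\le r!\,(v_J+C\beta^2)^r$. For small $\ve$, it follows that $\bE[e^{sU_J}\mid x_{b'}]\le2$ whenever $v_J\le1/(4s)+\beta^2$. The interval $I$ can be cut into at most $1+4sv_I$ such intervals. Hence $\bE e^{sU_I}\le2^{1+4sv_I}$, which proves \eqref{eq:mgf}.
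\end{proof}

\emph{Sixth step: choosing the blocks.} By scaling, assume that $\|a\|_{q,n}=1$, so that $a_j\le1$ for $j<n$. Put $D=Kq$, where $K\ge1$ is a large constant to be fixed at the end. The constants $C$ and $c$ will not depend on $K$. Define
\[
\bar a_i=\max_{j<n}\Big(a_j-\frac{|t_i-t_j|}{8D}\Big),\qquad i<n .
\]
Then $a_i\le\bar a_i\le1$ and $|\bar a_i-\bar a_{i'}|\le|t_i-t_{i'}|/(8D)$.

Start with $b_1=0$. Given $b_k<n$, put $\beta_k=2\bar a_{b_k}$. Let $b_{k+1}$ be the least $b\le n$ with $t_b-t_{b_k}\ge D\beta_k$, or $n$ if there is no such $b$. We stop when $b_{N+1}=n$. Write $I_k=[b_k,b_{k+1})$ and $v_k=v_{I_k}$.

For $j\in I_k$ we have $t_j-t_{b_k}<D\beta_k$, and so $a_j\le\beta_k/2+\beta_k/8\le\beta_k$. Since $t_{j+1}-t_j\le a_j^2\le\min\{\beta_k,\beta_k^2\}$, we get $v_k\le2D\beta_k$ for all $k$. For $k<N$ we also get
\begin{equation}\label{eq:blocks}
v_k\ge D\beta_k,\qquad|I_k|\ge D/\beta_k,\qquad|\beta_{k+1}-\beta_k|\le\beta_k/2 .
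\end{equation}

Say that $k$ has \emph{level} $l\ge0$ if $2^{-l}<\beta_k\le2^{1-l}$, and let $N_l$ be the number of such $k$. For each of them, the index $j$ attaining the maximum in $\bar a_{b_k}$ satisfies $2^{l+1}a_j>1$ and $|t_{b_k}-t_j|\le8Da_j$. The points $t_{b_k}$ of level $l$ are $D2^{-l}$-separated. So a given $j$ occurs for at most $1+16\cdot2^la_j\le9(2^{l+1}a_j)^q$ of them. Summing over $j$, we obtain
\begin{equation}\label{eq:count}
N_l\le9\cdot2^{(l+1)q}.
\end{equation}

We apply Lemma~\ref{lem:carry} to $I_1,\dots,I_{N-1}$ with $g_k=D\beta_k/4$. (If $N=1$ there is nothing to construct, and we take any $W$ independent of $x_0$.) Put $r_k=t_{b_k}-g_k$. By orthogonality,
\[
V_k:=\Lambda_k''(0)=v_{k-1}+g_{k-1}-g_k=r_k-r_{k-1}.
\]
If $k$ has level $l$, then \eqref{eq:blocks} gives $\frac23\beta_k\le\beta_{k-1}\le2\beta_k$ and $\frac12D2^{-l}\le V_k\le10D2^{-l}$. We take
\[
\tau_k=C_12^{-l},\qquad\nu_k=D2^l/(2C_1^2).
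\]
By Lemma~\ref{lem:bern}, $|\Lambda_k'''(z)|\le C\beta_kV_k$ for $|z|\le c/\beta_k$. Hence (i) and (ii) hold for a large constant $C_1$ which does not depend on $K$. Condition (iii) holds because $\tau_k^2\nu_k=D2^{-l}/2$, $g_{k-1}\ge D\beta_k/6$ and $g_{k-1}+v_{k-1}+v_k\le7D\beta_k$. Finally $\nu_k\ge\nu_0$ if $K$ is large. We thus obtain the variables $\zeta_k$ and $Y_k$.

\medskip
\emph{End of the proof.} For each level $l$, apply Lemma~\ref{lem:KMT} with $x=(l+1)q+3$ to the variables $\zeta_k/\tau_k$ of that level. Use independent auxiliary randomness for different levels. After rescaling, we get independent variables $Z_k\sim N(0,V_k)$. By \eqref{eq:count},
\begin{equation}\label{eq:levels}
\max_k\Big|\sum_{i=2}^k(\zeta_i-Z_i)\Big|\le C\sum_{l\ge0}2^{-l}(l+1)q\le Cq
\end{equation}
outside an event of probability at most $e^{-q}/4+C\sum_lN_le^{-cD2^l}$.

Let $W$ be a two-sided Brownian motion with $W(0)=0$ and $W(r_k)-W(r_{k-1})=Z_k$. It is a function of $(\zeta_k)_k$ and of fresh randomness. So it is independent of $x_{b_N}$, and hence of $x_n$.

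Let $1\le k<N$ and $b_{k+1}\le j\le b_{k+2}$. Then $|t_j-r_k|\le6D\beta_k$. When \eqref{eq:carry} holds, $|S_j-W(t_j)|$ is at most the left side of \eqref{eq:levels} plus
\[
|G_1|+|W(r_1)|+|Y_k|+\max_{J\subset I_{k+1}}|S_J|+\sup_{|s|\le6D\beta_k}|W(r_k+s)-W(r_k)| .
\]
For $j\le b_2$ we use the bound $\max_{J\subset I_1}|S_J|+\sup_{0\le s\le2D\beta_1}|W(s)|$ instead. By Lemma~\ref{lem:bern} and Gaussian tail bounds, a term attached to an index $k$ of level $l$ exceeds $D$ with probability at most $Ce^{-cD2^l}$.

Altogether, $\max_{j\le n}|S_j-W(t_j)|\le Cq+5D$ outside an event of probability at most
\[
\tfrac14e^{-q}+C\sum_{l\ge0}2^{(l+1)q}e^{-cKq2^l}.
\]
This is at most $e^{-q}/2$ for a sufficiently large $K$, independent of $n$ and $q$. Proposition~\ref{prop:mart} and Theorem~\ref{thm:seq} are proved. \qed

\medskip
The independence of $W$ and $x_n$ allows us to pass to infinite sequences.

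\begin{corollary}\label{cor:as}
Assume (A1)--(A3), and let $t_k$ be as in the first step. Let $0=n_0<n_1<\cdots$ and $q_i\ge2$ satisfy $\sum_ie^{-q_i}<\infty$, and put $R_i=q_i\|a\|_{q_i,n_i}$. There is a coupling with a Brownian motion $W$ such that almost surely, uniformly in $k<n_i$ and in real functions $\eta$ on $X_k$ with $|\eta|\le a_k$, the variable $S=S_k+\eta(x_k)$ satisfies
\[
|S-W(t_k)|+|S-W(\bE S^2)|+\big|\,\|S\|_{L^2}-\sqrt{t_k}\,\big|=O(R_1+\dots+R_i).
\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:mart} with $q=q_i$ to the functions $\tilde\varphi_j$, $n_{i-1}\le j<n_i$. Realize the resulting Brownian motion $W_i$ as a function of $x_{n_{i-1}}$ and $U_i$, where the $U_i$ are independent uniform variables, independent of $x_0$. Then $W_i$ is independent of $(x_{n_i},U_{i+1},U_{i+2},\dots)$, and hence of $(W_{i+1},W_{i+2},\dots)$. So the $W_i$ are mutually independent.

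Concatenate their initial pieces of lengths $t_{n_i}-t_{n_{i-1}}$ into a Brownian motion $W$, continuing it independently if $\sup_kt_k<\infty$. By the Borel--Cantelli lemma,
\[
\max_{k\le n_i}|M_k-W(t_k)|=O(R_1+\dots+R_i)\qquad\text{a.s.}
\]
By \eqref{eq:mart}, $|S-M_k|\le\tilde a_k\le CR_i$ and $0\le\bE S^2-t_k\le\tilde a_k^2$. It remains to apply \eqref{eq:osc} with $q=q_i$ and $c_k=\tilde a_k$, $k<n_i$, and the Borel--Cantelli lemma again.
\end{proof}

\section{Main result}\label{sec:main}

We return to the setting of Section~\ref{sec:maps}. Fix any measurable set $E\subset\Om$ with $\bbP(E)>0$ on which $\mathcal K$ is bounded. The inducing set of \cite[Section 4]{DH} has this property. Let $1\le m_1(\om)<m_2(\om)<\cdots$ be the successive times at which $\sigma^n\om\in E$, and put
\[
A^*(\om)=\max_{1\le n\le m_1(\om)}\|S_n^\om\psi\|_\infty,\qquad\sigma_{\om,n}=\|S_n^\om\psi\|_{L^2(\mu_\om)}.
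\]

The hypothesis of \cite{DH} is that $A(\om)=\|S_{m_1(\om)}^\om\psi\|_\infty$ belongs to $L^p(\bbP)$. It implies that $A^*\in L^p(E)$. Indeed, for $1\le n<m_1(\om)$ we have
\[
S_n^\om\psi=S^\om_{m_1(\om)}\psi-S^{\sigma^n\om}_{m_1(\sigma^n\om)}\psi\circ f_\om^n .
\]
Thus $A^*(\om)\le2\max_{0\le n<m_1(\om)}A(\sigma^n\om)$, and Kac's formula gives $\int_E(A^*)^p\,d\bbP\le2^p\int_\Om A^p\,d\bbP$.

\begin{theorem}\label{thm:main}
In each of the following three cases, for $\bbP$-a.e.\ $\om$ there is a coupling of the process $(S_n^\om\psi)_n$ on $(\cE_\om,\mu_\om)$ with a standard Brownian motion $W$ such that the stated estimate holds almost surely.
\begin{itemize}
\item[(i)] If $\int_E(A^*)^p\,d\bbP<\infty$ for some $2\le p<\infty$, then
\[
S_n^\om\psi-W(\sigma_{\om,n}^2)=o(n^{1/p}).
\]
\item[(ii)] If $\int_Ee^{\delta(A^*)^\kappa}\,d\bbP<\infty$ for some $\delta,\kappa>0$, then
\[
S_n^\om\psi-W(\sigma_{\om,n}^2)=O\big((\log n)^{1+1/\kappa}\big).
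\]
\item[(iii)] If $A^*$ is bounded on $E$, then
\[
S_n^\om\psi-W(\sigma_{\om,n}^2)=O(\log n).
\]
\end{itemize}
Moreover, in each case there are independent centered Gaussian variables $Z_j$ such that the same estimate holds for $S_n^\om\psi-\sum_{j<n}Z_j$ and for $\sigma_{\om,n}-\|\sum_{j<n}Z_j\|_{L^2}$.
\end{theorem}

\begin{remark}
For $p=6$, the exponents $a_p=7/15$ and $a_p/2+1/4=29/60$ of \cite{DH} both become $1/6$. We do not assume that the asymptotic variance is positive. Case (iii) applies, with $E=\Om$, whenever $\mathcal K$ and $\psi$ are bounded.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a typical $\om$, and put $m_0=0$, $m_j=m_j(\om)$ and $\om_j=\sigma^{m_j}\om$. Since $\om_j\in E$ for $j\ge1$, we have $\sup_j\mathcal K(\om_j)<\infty$. By Lemma~\ref{lem:induce}, conditions (A1)--(A3) hold with
\[
X_j=\cE_{\om_j},\quad T_j=f_{\om_j}^{m_{j+1}-m_j},\quad\cB_j=\mathcal H_{\om_j},\quad\varphi_j=\Psi_j,\quad a_j=1+A^*(\om_j).
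\]
Given $n$, let $k=k(n)\le n$ satisfy $m_k\le n<m_{k+1}$. Then $S_n^\om\psi=S_k+\eta(x_k)$, where $\eta=S^{\om_k}_{n-m_k}\psi$ satisfies $|\eta|\le a_k$. We apply Corollary~\ref{cor:as} and set $Z_n=W(t_{k(n+1)})-W(t_{k(n)})$. It remains to choose $n_i$ and $q_i$ so that $R_1+\dots+R_i$ has the required order for $n_{i-1}\le n<n_i$.

The first return map preserves $\bbP(\cdot\mid E)$, so the $a_j$ are identically distributed under this measure. Almost sure statements about their tail behavior extend to $\bbP$-a.e.\ $\om\in\Om$, since $\om\mapsto\om_1$ is nonsingular.

In case (i), the variables $a_j^p$ are integrable. Hence $a_j^p\le j$ eventually, and the series $\sum_jj^{-2}a_j^{2p}\one_{\{a_j^p\le j\}}$ has finite expectation. So $\sum_jj^{-2}a_j^{2p}<\infty$ almost surely. Consequently, the numbers $\ve_i=2^{-i/p}\|a\|_{2p,2^i}$ satisfy $\sum_i\ve_i^{2p}<\infty$. Take
\[
n_i=2^i,\qquad q_i=\max\{2p,\ \ve_i^{-1/2}\}.
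\]
Then $e^{-q_i}\le C_p\ve_i^{2p}$ is summable, and $R_i\le q_i\ve_i2^{i/p}=o(2^{i/p})$. Thus $R_1+\dots+R_i=o(2^{i/p})$.

In cases (ii) and (iii), we have $a_j=O((\log j)^s)$, with $s=1/\kappa$ (by the Borel--Cantelli lemma) and $s=0$ respectively. Take $n_i=2^{2^i}$ and $q_i=2^i$. Then $n_i^{1/q_i}=2$, so $R_i=O(2^{i(1+s)})$. Thus $R_1+\dots+R_i=O((\log n_{i-1})^{1+s})$.
\end{proof}

The next proposition shows that the three rates are optimal. For the last two we use the classical argument of Erd\H os and R\'enyi \cite{ER}.

\begin{proposition}\label{prop:sharp}
Let $p\ge2$, $\kappa>0$, and let $\ve_n>0$ tend to $0$. In each case of Theorem~\ref{thm:main} there is a system satisfying its hypothesis such that, for a.e.\ $\om$ and every coupling, the error $\Delta_n=|S_n^\om\psi-W(\sigma_{\om,n}^2)|$ almost surely satisfies, respectively,
\[
\limsup_n\frac{\Delta_n}{\ve_nn^{1/p}}=\infty,\qquad\limsup_n\frac{\Delta_n}{(\log n)^{1+1/\kappa}}>0,\qquad\limsup_n\frac{\Delta_n}{\log n}>0.
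\]
\end{proposition}

\begin{proof}
Let every $f_\om$ be the shift on $\{-1,1\}^{\mathbb N_0}$, with $\rho(x,x')=2^{-\min\{i:x_i\ne x_i'\}}$ and $\xi=1$. Let $\phi=0$ and $\psi_\om(x)=b(\om)x_0$, where $b>0$. We may take $H=1$ and $E=\Om$, and then $A^*=b$. Put $b_n=b(\sigma^n\om)$. The increments of $S_n^\om\psi$ are $\pm b_n$, while those of $W(\sigma^2_{\om,n})$ are independent $N(0,b_n^2)$ variables.

For (i), choose integers $n_i$ with $n_1\ge4$, $n_{i+1}\ge2n_i$, and $\ve_n\le4^{-i}$ for all $n\ge n_i$. Let the $b_n$ be independent and identically distributed, equal to $2^{-i}n_i^{1/p}$ with probability $1/n_i$ for each $i$, and to $1$ with the remaining probability. Then $b\in L^p$. Almost surely, for infinitely many $i$ there is $n\in(n_i,2n_i]$ with $b_n=2^{-i}n_i^{1/p}$. For infinitely many of these $n$ the Gaussian increment exceeds $2b_n$. Then $\max\{\Delta_n,\Delta_{n+1}\}\ge b_n/2$, which proves the first assertion.

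Next, suppose that $b_n=b$ on a time interval of large length $\ell$. Cut it into windows of length $w=\lfloor(\log\ell)/8\rfloor$. On each window the Brownian increment exceeds $2bw$ with probability at least $e^{-3w}\ge\ell^{-3/8}$, independently of the other windows. The increment of $S_n^\om\psi$ is at most $bw$. So, with probability at least $1-e^{-\sqrt\ell}$, we have $\Delta_n\ge bw/2$ at an endpoint of some window. Taking $b\equiv1$ and $\ell=2^i$ proves the third assertion.

For (ii), let $(b_n)$ be the stationary renewal process made of independent runs. A run has type $i\ge1$ with probability proportional to $8^{-i}$, in which case it has length $2^i$ and value $i^{1/\kappa}$. Then $\int e^{b^\kappa}d\bbP\le C\sum_i(e/4)^i<\infty$. Almost surely, for all large $i$, a run of type $i$ occurs among the first $9^i$ runs, and so ends before time $C9^i$. By the previous paragraph it produces an error of at least $ci^{1+1/\kappa}$.
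\end{proof}

\section{Deterministic maps}\label{sec:det}

In the stationary case, condition (A3) can be dropped.

\begin{theorem}\label{thm:stat}
Suppose that $X_j,\mu_j,T_j,\cB_j,\varphi_j$ and $a_j=a$ do not depend on $j$, and that (A1) and (A2) hold. Then $\Sigma^2=\lim_n\sigma_n^2/n$ exists, and there is a coupling with a Brownian motion such that
\[
S_n=W(n\Sigma^2)+O(\log n)\qquad\text{a.s.}
\]
\end{theorem}

\begin{proof}
Constants may now depend on the system and on $\varphi$. Correlations decay exponentially, so $\sigma_n^2=n\Sigma^2+c_0+O(\theta^n)$ for some $c_0\in\mathbb R$.

Suppose first that $\Sigma=0$. By stationarity and the contraction in the proof of Lemma~\ref{lem:pert}, $\Lambda_{[0,n)}=n\Lambda+O(1)$ uniformly on $|z|\le\ve/a$, for some analytic function $\Lambda$. Since $\sigma_n$ is bounded, $|\bE e^{itS_n}-1|\le Ct^2$. Hence $\Lambda(it)=0$ for small real $t$, and $\Lambda\equiv0$. So $\sup_n\bE e^{\ve|S_n|/a}<\infty$, and $S_n=O(\log n)$ by the Borel--Cantelli lemma.

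Suppose now that $\Sigma>0$, and let $n$ be large. Use $N=\lfloor n/\ell\rfloor$ blocks of length $\ell=\lceil K\log n\rceil$, and put
\[
g_k=V:=\sigma_{2\ell}^2-\sigma_\ell^2=\ell\Sigma^2+O(\theta^\ell).
\]
The function \eqref{eq:Lk} has $\Lambda_k''(0)=V$. By Lemma~\ref{lem:pert} and Cauchy's inequality, $|\Lambda_k'''|\le C\ell$ on $|z|\le\ve/(2a)$. So Lemma~\ref{lem:carry} applies with $\tau_k=\tau$ a large constant independent of $K$, and $\nu_k=V/\tau^2$. Apply Lemma~\ref{lem:KMT} with $x=2\log n$, and choose $W$ with $Z_2+\dots+Z_k=W((k-1)V)$. As before, $W$ is independent of $x_n$.

Partial sums within a block are at most $a\ell$. For large $K$, we have $|j\Sigma^2-(k-1)V|\le C\ell$ whenever $k\ell\le j\le(k+1)\ell$ and $k\le N$. The variables $G_1$ and $Y_k$, and the oscillations of $W$ over the relevant intervals of length $C\ell$, each exceed $(a+1)\ell$ with probability at most $Ce^{-c\ell}$. For large $K$ we conclude that
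\[
\bP\Big(\max_{j\le n}|S_j-W(j\Sigma^2)|>C\ell\Big)\le n^{-2}+Cne^{-c\ell}\le1/n.
\]
Concatenating these couplings along $n_i=2^{2^i}$, as in the proof of Corollary~\ref{cor:as}, gives the result.
\end{proof}

By Lemma~\ref{lem:induce} with $\Om$ a single point, Theorem~\ref{thm:stat} applies to H\"older observables and Gibbs measures of topologically exact distance expanding maps. These include the doubling map and mixing subshifts of finite type. The following corollary proves the full conjecture stated in \cite[Section 1]{CDKM2}.

\begin{corollary}\label{cor:tower}
Let $f$ be a nonuniformly expanding map in the sense of \cite[Section 2.1]{CDKM2}, whose return time has exponential tails, and let $\mu$ be its invariant measure. For every H\"older function $\varphi$ with $\int\varphi\,d\mu=0$ there are $\Sigma^2\ge0$ and a coupling with a Brownian motion such that
\[
\sum_{j<n}\varphi\circ f^j=W(n\Sigma^2)+O(\log n)\qquad\text{a.s.}
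\]
\end{corollary}

\begin{proof}
By \cite[Section 2.2]{CDKM2}, which builds on \cite{Kor,CDKM1}, the process $(\varphi\circ f^j)_j$ has the law of a process $(\psi\circ T^j)_j$ of the following form. There are a countable probability space $(\mathcal A,P)$ and a function $h\colon\mathcal A\to\mathbb N$ with an exponential moment. The map $T$ acts on the tower
\[
X=\{(y,j):y\in\mathcal A^{\mathbb N_0},\ 0\le j<h(y_0)\}
\]
over the Bernoulli shift. Its invariant probability measure, again denoted by $\mu$, is the normalized product of $P^{\mathbb N_0}$ and counting measure. The function $\psi$ is bounded. For some $\vartheta<1$, the functions $\psi(\cdot,j)$ are uniformly Lipschitz for the metric $\vartheta^{\min\{i:y_i\ne y_i'\}}$.

If $d=\gcd h>1$, consider $T^d$ on the levels divisible by $d$, with the observable $\sum_{i<d}\psi\circ T^i$. This is a system of the same form, with height $h/d$. The first entrance map to these levels takes fewer than $d$ steps and carries $\mu$ to its normalized restriction. The sums change by $O(1)$, and rounding $n$ to a multiple of $d$ changes $W(n\Sigma^2)$ by $O(\sqrt{\log n})$. So we may assume that $\gcd h=1$, in which case $T$ is mixing.

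Choose $s>0$ with $\int e^{3sh}\,dP<\infty$. As in \cite{Young}, we use a weighted norm,
\[
\|g\|=\sup_je^{-sj}\big(\sup|g(\cdot,j)|+\Lip g(\cdot,j)\big).
\]
Its unit ball is precompact in $L^1(\mu)$, and multiplication by $\psi$ is a bounded operator. We check that the transfer operator $L$ satisfies (A1); then (A2) follows.

Let $w_1,w_2,\dots$ be independent with law $P$. For $k\ge1$, let $r$ be the first index with $h(w_1)+\dots+h(w_r)\ge k$, and let $j'$ be the overshoot. Then
\[
F_k(y):=L^kg(y,0)=\bE\,g(w_r\cdots w_1y,\ j').
\]
Summing over the last renewal time before $k$ gives $\bE e^{2sj'}\le\int he^{2sh}\,dP<\infty$. Thus $F_k$ is bounded, and $\Lip F_k\le\|g\|\,\bE[\vartheta^re^{sj'}]$. The last expectation tends to $0$ as $k\to\infty$, by the Cauchy--Schwarz inequality and because $r\to\infty$ almost surely.

Let $g$ be centered. The integral $\int F_k\,dP^{\mathbb N_0}$ is a constant multiple of $\int g\cdot\one_{\{j=0\}}\circ T^k\,d\mu$. By mixing and precompactness, it tends to $0$ uniformly over $\|g\|\le1$. So $\sup|F_k|+\Lip F_k\le\delta_k\|g\|$ for all $k\ge0$, with $\delta_k\to0$.

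Finally, $L^ng(y,j)$ equals $F_{n-j}(y)$ for $j\le n$ and $g(y,j-n)$ for $j>n$. Hence
\[
\|L^ng\|\le\max\Big\{e^{-sn},\ \max_{0\le j\le n}e^{-sj}\delta_{n-j}\Big\}\|g\| .
\]
The norm of $L^n$ on centered functions therefore tends to $0$, and by submultiplicativity it does so exponentially fast. Theorem~\ref{thm:stat} now applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLW} I. Berkes, W. Liu and W. B. Wu, \emph{Koml\'os--Major--Tusn\'ady approximation under dependence}, Ann. Probab. \textbf{42} (2014), 794--817.

\bibitem{CR} J.-P. Conze and A. Raugi, \emph{Limit theorems for sequential expanding dynamical systems on $[0,1]$}, Contemp. Math. \textbf{430} (2007), 89--121.

\bibitem{CDKM1} C. Cuny, J. Dedecker, A. Korepanov and F. Merlev\`ede, \emph{Rates in almost sure invariance principle for slowly mixing dynamical systems}, Ergodic Theory Dynam. Systems \textbf{40} (2020), 2317--2348.

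\bibitem{CDKM2} C. Cuny, J. Dedecker, A. Korepanov and F. Merlev\`ede, \emph{Rates in almost sure invariance principle for quickly mixing dynamical systems}, Stoch. Dyn. \textbf{20} (2020); arXiv:1811.09094.

\bibitem{DoH} D. Dolgopyat and Y. Hafouta, \emph{Rates of convergence in CLT and ASIP for sequences of expanding maps}, arXiv:2401.08802.

\bibitem{DFGTV} D. Dragi\v cevi\'c, G. Froyland, C. Gonz\'alez-Tokman and S. Vaienti, \emph{Almost sure invariance principle for random piecewise expanding maps}, Nonlinearity \textbf{31} (2018), 2252--2280.

\bibitem{DH} D. Dragi\v cevi\'c and Y. Hafouta, \emph{Almost sure invariance principle for random distance expanding maps with a nonuniform decay of correlations}, in: Thermodynamic Formalism, Lecture Notes in Math. 2290, Springer, 2021; arXiv:2005.01114.

\bibitem{DH2} D. Dragi\v cevi\'c and Y. Hafouta, \emph{Almost sure invariance principle for random dynamical systems via Gou\"ezel's approach}, Nonlinearity \textbf{34} (2021), 6773--6798.

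\bibitem{DHS} D. Dragi\v cevi\'c, Y. Hafouta and J. Sedro, \emph{A vector-valued almost sure invariance principle for random expanding on average cocycles}, arXiv:2108.08714.

\bibitem{ER} P. Erd\H os and A. R\'enyi, \emph{On a new law of large numbers}, J. Analyse Math. \textbf{23} (1970), 103--111.

\bibitem{GZ} F. G\"otze and A. Yu. Zaitsev, \emph{Multidimensional Hungarian construction for vectors with almost Gaussian smooth distributions}, in: Asymptotic Methods in Probability and Statistics with Applications, Birkh\"auser, 2001.

\bibitem{GO} S. Gou\"ezel, \emph{Almost sure invariance principle for dynamical systems by spectral methods}, Ann. Probab. \textbf{38} (2010), 1639--1671.

\bibitem{Haf} Y. Hafouta, \emph{Explicit conditions for the CLT and related results for non-uniformly partially expanding random dynamical systems via effective RPF rates}, arXiv:2208.00518.

\bibitem{HK} Y. Hafouta and Y. Kifer, \emph{Nonconventional Limit Theorems and Random Dynamics}, World Scientific, 2018.

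\bibitem{Kal} O. Kallenberg, \emph{Foundations of Modern Probability}, 2nd ed., Springer, 2002.

\bibitem{KW} S. Karmakar and W. B. Wu, \emph{Optimal Gaussian approximation for multiple time series}, Statist. Sinica \textbf{30} (2020), 1399--1417.

\bibitem{Kifer} Y. Kifer, \emph{Limit theorems for random transformations and processes in random environments}, Trans. Amer. Math. Soc. \textbf{350} (1998), 1481--1518.

\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady, \emph{An approximation of partial sums of independent RV's, and the sample DF. I, II}, Z. Wahrsch. Verw. Gebiete \textbf{32} (1975), 111--131; \textbf{34} (1976), 33--58.

\bibitem{Kor} A. Korepanov, \emph{Rates in almost sure invariance principle for dynamical systems with some hyperbolicity}, Comm. Math. Phys. \textbf{363} (2018), 173--190.

\bibitem{Major} P. Major, \emph{The approximation of partial sums of independent RV's}, Z. Wahrsch. Verw. Gebiete \textbf{35} (1976), 213--220.

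\bibitem{MSU} V. Mayer, B. Skorulski and M. Urba\'nski, \emph{Distance Expanding Random Mappings, Thermodynamical Formalism, Gibbs Measures and Fractal Geometry}, Lecture Notes in Math. 2036, Springer, 2011.

\bibitem{MR} F. Merlev\`ede and E. Rio, \emph{Strong approximation for additive functionals of geometrically ergodic Markov chains}, Electron. J. Probab. \textbf{20} (2015), no. 14.

\bibitem{Sak} A. I. Sakhanenko, \emph{Estimates in the invariance principle in terms of truncated power moments}, Siberian Math. J. \textbf{47} (2006), 1113--1127.

\bibitem{Young} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. \textbf{147} (1998), 585--650.

\end{thebibliography}
\end{document}
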